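\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\tf}{\textsc f}
\newcommand{\sa}{\mathsf a}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The critical behavior of the copolymer with random charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In this paper we determine the critical behavior of the copolymer near a selective interface with independent random charges. For every positive coupling, the free energy at distance $\eps$ from the critical curve is $\exp(-(K+o(1))/\sqrt\eps)$, with $0<K<\infty$. This is the singularity conjectured by Derrida and Retaux for disordered depinning transitions. We also prove that the polymer is transient, and rescales to the Brownian meander, in the whole delocalized region, the critical curve included.

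\section{Introduction and main results}

\subsection{The model}
We use the setting of Caravenna's thesis \cite[Ch.~1]{C}. Let $S$ be the simple symmetric random walk on $\mathbb Z$, with law $\mathbf P$. The charges $\omega_n$ are IID with law $\Pb$, mean zero and variance one, and $\mathsf M(z):=\E e^{z\omega_1}<\infty$ for all real $z$. For $\lambda>0$, $h\ge0$ and even $N$, the copolymer measure is given by
\[
\frac{d\mathbf P_{N,\omega}}{d\mathbf P}(S)=\frac1{Z_{N,\omega}}
\exp\Big(-2\lambda\sum_{n=1}^N(\omega_n+h)\ind_{\{S_{n-1}+S_n<0\}}\Big).
\]
We write $Z_{N,\omega}(0)$ for the partition function restricted to $S_N=0$. The free energy
\[
\tf(\lambda,h)=\lim_{N\to\infty}\frac1N\log Z_{N,\omega}(0)
\]
exists almost surely and is not random. There is a critical value $h_c(\lambda)$ such that $\tf>0$ for $h<h_c(\lambda)$ (localization) and $\tf=0$ for $h\ge h_c(\lambda)$ (delocalization).

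\subsection{An overview of the literature}
Set $h^{(\theta)}(\lambda):=(2\theta\lambda)^{-1}\log\mathsf M(-2\theta\lambda)$. Theorem~1.4 of \cite{C}, which builds on \cite{BdH,BG}, places $h_c$ between $h^{(2/3)}$ and $h^{(1)}$. The numerical study in \cite[Ch.~2]{C} indicates that neither bound is attained. After partial results, see in particular \cite{BGLT}, Bolthausen, den Hollander and Opoku \cite[Cor.~1.3 and~1.4]{BdHO} proved that
\begin{equation}\label{strict}
h^{(2/3)}(\lambda)<h_c(\lambda)<h^{(1)}(\lambda)\qquad\text{for every }\lambda>0.
\end{equation}
This is the only non-classical result that our proofs use.

For periodic charges, the main theorems of \cite[Ch.~4]{C} describe the partition function and the paths in every regime. In particular, on the critical curve the polymer is null recurrent and rescales to the modulus of a Brownian motion. For random charges the thesis conjectures that $Z_{N,\omega}(0)\to0$, and that the scaling limit is the meander, when $h>h_c$. It leaves the critical case open. For $h>h_c$ the number of returns is known to be $O(\log N)$ \cite{GT1,BdHO}. For the related pinning model, strictly inside the delocalized phase, the pinned partition functions are summable \cite{Mou} and the last contact is tight \cite{AZ}.

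For the free energy, the best bound known to us is the smoothing inequality $\tf(\lambda,h_c-\eps)=O(\eps^2)$ \cite{GT2,CdH}. Monthus \cite{Mon} predicted $\exp(-c/\eps)$ for the copolymer. Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} predicted $\exp(-K/\sqrt\eps)$ for pinning models.

Berger, Giacomin and Lacoin \cite{BGL} proved that the transition has infinite order when the excursion length has a slowly varying tail. In that case $h_c$ is explicit, and they point to models with an unknown critical point as the main obstacle. For the recursive toy model of \cite{DR}, whose critical point is also explicit, the free energy is $\exp(-\eps^{-1/2+o(1)})$ \cite{CDDHLS}. The sharp form has been obtained for exactly solvable versions of that model \cite{HMP,AHM}.

\subsection{The main results}

\begin{theorem}[Essential singularity]\label{th:F}
For every $\lambda>0$ there is $K\in(0,\infty)$, depending on $\lambda$ and on the law of $\omega_1$, such that
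\[
\tf\big(\lambda,h_c(\lambda)-\eps\big)=\exp\Big(-\frac{K+o(1)}{\sqrt\eps}\Big)\qquad(\eps\searrow0).
\]
\end{theorem}

Thus the transition has infinite order, and the form $\exp(-c/\eps)$ is ruled out. The proof gives $K=2\pi/\sqrt{3\kappa}$, where $\kappa$ is the limit constructed in Proposition~\ref{pr:kappa}. We have no closed formula for $\kappa$ or for $h_c$, and we do not treat pinning models.

\begin{theorem}[Delocalization up to the critical curve]\label{th:path}
Let $\lambda>0$ and $h\ge h_c(\lambda)$, and set $G:=\sum_{n\ge0}Z_{2n,\omega}(0)$.
\begin{enumerate}
\item There is $C$ such that $\Pb(G>z)\le Cz^{-2/3}$ for all $z>0$. In particular $Z_{N,\omega}(0)\to0$ almost surely.
\item Let $\Lambda_N$ be the last time $n\le N$ with $S_n\le0$. In $\Pb$--probability, for every $a\ge0$,
\[
\sqrt{2\pi N}\,Z_{N,\omega}\to G,\qquad
\mathbf P_{N,\omega}(\Lambda_N=2a)\to Z_{2a,\omega}(0)/G .
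\]
\item The law of $(S_{\lfloor Ns\rfloor}/\sqrt N)_{s\in[0,1]}$ under $\mathbf P_{N,\omega}$ converges weakly, in $\Pb$--probability, to the law of the Brownian meander.
\end{enumerate}
\end{theorem}

The critical polymer is therefore transient, in contrast with the periodic case. For $h<h^{(1)}(\lambda)$ the convergence of $\sqrt N Z_{N,\omega}$ is not almost sure, by \cite[Prop.~4.1]{GT1}.

\subsection{General strategy}
Let $y_L$ be the partition function of a block of length $L$ with free endpoints, multiplied by the probability of a positive excursion of length $L$. Put $x=\frac23\log y_L$ and $t=\log L$, and weight the law of $x$ by $e^x$. As $t$ grows, $x$ decreases at unit speed, and two blocks with positive values merge by adding them. This suggests that the weighted density obeys
\begin{equation}\label{DR}
\partial_tf=\partial_xf+f*f\qquad(x>0).
\end{equation}
We prove a weak form of \eqref{DR} with summable errors. The critical point is detected by the convergence of the first moment of $f$ to $1/2$. The dependence on $h$ is then obtained from convexity. Finally, Liouville's theorem identifies the near--critical scaling limit, and its explosion time gives $K$.

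Equation \eqref{DR}, its exponential solutions and the role of their explosion are due to Derrida and Retaux \cite{DR}; see also \cite{CDDS}. The equation has the form of Simon's $A$--equation \cite{Si}, which suggests the linearization in \S\ref{sec:rigid}. The recursions for the first and third moments have exact counterparts in the toy model \cite{CEGM,CDDHLS}. We also use rare stretches \cite{BG}, the stopping time argument of \cite[Ch.~2]{C}, and coarse graining with fractional moments \cite{DGLT,BGLT}. The comparison of a sum of partition functions with their maximum was inspired by the work of Junk and Lacoin \cite{JL} on directed polymers.

\subsection{Outline of the exposition}
Section~\ref{sec:crit} contains the a priori estimates at $h_c$. Section~\ref{sec:step} analyzes one change of scale, and Section~\ref{sec:flow} iterates it. Theorems~\ref{th:F} and~\ref{th:path} are proved in Sections~\ref{sec:limit} and~\ref{sec:path}. Two lemmas used in Section~\ref{sec:limit} are proved in the Appendix.

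\section{Estimates at the critical point}\label{sec:crit}

\subsection{Notation}
We fix $\lambda>0$, set $\gamma:=2/3$, and measure time in units of two steps. Let $k(n)$ be half the probability that $S$ first returns to $0$ at time $2n$. Then $k$ is decreasing, $\sum_n k(n)=1/2$, and
\[
k(n)=c_0n^{-3/2}\big(1+O(1/n)\big),\qquad c_0=1/(4\sqrt\pi).
\]
Set
\begin{gather*}
V_n:=-2\lambda\sum_{i=1}^{2n}(\omega_i+h),\qquad w(a,b):=k(b-a)\big(1+e^{V_b-V_a}\big),\\
Z(a,b):=\sum_{a=a_0<\dots<a_r=b}\ \prod_{i=1}^r w(a_{i-1},a_i),\qquad Z(a,a):=1 .
\end{gather*}
We call the $a_i$ \emph{contacts}. The two terms of $w$ correspond to a positive and a negative excursion. We have $Z(0,n)=Z_{2n,\omega}(0)$, so that $F:=\lim n^{-1}\log Z(0,n)=2\tf$. Also $Z(a,b)Z(b,b')\le Z(a,b')$.

Note that $\E e^{\theta V_1}=\exp(4\lambda\theta(h^{(\theta)}-h))$, where $h^{(\theta)}$ is continuous and increasing in $\theta$. By \eqref{strict} we can fix $\gamma<\gamma_1<\gamma_2<1$ and a compact interval $U_0$, with $h_c$ in its interior, on which
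\begin{equation}\label{gam}
\E e^{V_1/2}<1,\qquad \E e^{\gamma_1V_1}<1,\qquad \E e^{\gamma_2V_1}>1 .
\end{equation}
Unless otherwise stated $h\in U_0$, and the positive constants $c,C$ do not depend on $h$.

For an interval $I$ of integers we put
\[
Y_I:=\sum_{a\le b\in I}Z(a,b),\qquad y_L:=c_0L^{-3/2}Y_{(0,L]} .
\]
Once $L$ is fixed, $y_1,y_2,\dots$ denote the IID copies of $y_L$ attached to the blocks $I_i=((i-1)L,iL]$. A \emph{scale} is a number $t=\log L$, where $L\ge4$ is a power of two. We define a measure $\mu_t$ on $\mathbb R$ by
\[
\mu_t(\varphi):=\E\big[y_L^\gamma\,\varphi(\gamma\log y_L)\big],
\]
and we set
\[
m_t:=\mu_t(\mathbb R),\quad M_{p,t}:=\int(x^+)^p\mu_t(dx),\quad
D_t:=2M_{1,t}-1,\quad Q_t:=\frac{D_t}{M_{3,t}} .
\]
The index $t$ is often omitted. The quantities $m_t$ and $M_{p,t}$ are finite and continuous in $h$. Since $Y_{(0,L]}\ge L$,
\begin{equation}\label{supp}
y_L\ge c_0L^{-1/2},\qquad\text{so }\mu_t\text{ is carried by }[-t/3-C,\infty).
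\end{equation}

\subsection{Rare stretches}
An excursion from $I_i$ to $I_{i+d}$ has weight at least $k((d+1)L)$, and for every block
\begin{equation}\label{jump}
k((d+1)L)\,Y_{I_j}\ge c_1d^{-3/2}y_j\qquad(d\ge1),
\end{equation}
with a constant $c_1\in(0,1)$.

\begin{lemma}\label{le:rare}
There is $C_0\ge1$ such that, for all $L\in\mathbb N$ and $z>0$, if $p:=\Pb(y_L>z)\ge C_0z^{-\gamma}$ then $F\ge p/L$.
\end{lemma}

\begin{proof}
Keep the trajectories which visit exactly the blocks with $y_i>z$. The distances between these blocks are geometric with mean $1/p$. By \eqref{jump}, the law of large numbers and Jensen's inequality, $F\ge(p/L)\log(c_1zp^{3/2})$.
\end{proof}

\begin{lemma}\label{le:prod}
Suppose that $F=0$. Let $B\in\mathbb N$, and let $\Pi_1,\Pi_2,\dots$ be IID and nonnegative, with $\Pi_1\cdots\Pi_r\le Y_{(0,rB]}$ for all $r$. Then $\E\Pi_1^\gamma\le1$.
\end{lemma}

\begin{proof}
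By truncation we may assume that $\Pi_1\le A$ for some $A>1$. Lemma~\ref{le:rare} gives $\Pb(\Pi_1\cdots\Pi_r>z)\le CrBz^{-\gamma}$. Integrating up to $z=A^r$, we get $(\E\Pi_1^\gamma)^r\le1+CBr^2\log A$. Now let $r\to\infty$.
\end{proof}

\begin{proposition}\label{pr:apriori}
At $h=h_c$ we have $\Pb(G>z)\le Cz^{-\gamma}$, $\sup_tM_{1,t}<\infty$, and $m_t\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: the maximum.} Let $z\ge1$ and $\sigma:=\inf\{n:Z(0,n)>z\}$. Starting at site $1$ and restarting after each time $\sigma\wedge B$, we obtain IID copies of $Z(0,\sigma)\ind_{\{\sigma\le B\}}$. The product of the first $r$ of them is at most $Y_{(0,r(B+1)]}$. By Lemma~\ref{le:prod}, letting $B\to\infty$,
\[
\Pb(\sigma<\infty)\le z^{-\gamma}.
\]

\emph{Step 2: the sum.} Since $\E e^{\gamma_2V_1}>1$, the Cram\'er functional of $V_1$ is smaller than $\gamma_2q$ at some $q>0$. By Cram\'er's theorem, after decreasing $q$ slightly, there is $l_0$ such that
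\[
\Pb\big(Z(0,l)>e^{ql}\big)\ge\Pb\big(k(l)e^{V_l}>e^{ql}\big)\ge e^{-\gamma_2ql}\qquad(l\ge l_0).
\]
Let $X_l$ be the number of times $n<\sigma$ with $Z(0,n)\ge ze^{-ql}$. Whether $n$ is such a time is independent of $Z(n,n+l)$. If it is, and if $Z(n,n+l)>e^{ql}$, then $n<\sigma\le n+l$. This can happen for at most $l$ values of $n$, and only when $\sigma<\infty$. Hence $e^{-\gamma_2ql}\,\E X_l\le lz^{-\gamma}$. As $\gamma_2<1$,
\[
\E\sum_{n<\sigma}Z(0,n)\le z\,\E X_{l_0}+z\sum_{l>l_0}e^{-q(l-1)}\E X_l\le Cz^{1-\gamma}.
\]
Markov's inequality and Step 1 give the bound on $G$.

\emph{Step 3: the moments.} Now let $\sigma\ge1$ be a stopping time for the sequence $(y_i)$. By \eqref{jump}, Lemma~\ref{le:prod} applies to the successive copies of $c_1\sigma^{-3/2}y_\sigma\ind_{\{\sigma\le B\}}$. Therefore
\[
\E[\sigma^{-1}y_\sigma^\gamma;\ \sigma<\infty]\le C.
\]
The choice $\sigma=1$ gives $m\le C$. Next take $\sigma=\inf\{i:y_i>Ai^{3/2}\}$. For a large constant $A$ we have $\Pb(\sigma<\infty)\le m/A^\gamma\le1/2$, so that
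\[
C\ge\frac12\sum_{i\ge1}\frac1i\,\E[y_L^\gamma;\ y_L>Ai^{3/2}]\ge\frac12\big(M_1-m\log A\big).
\]
Thus $M_1\le C$, and the variables $y_L^\gamma$ are uniformly integrable. Finally,
\[
\sum_jk(2^{j+1})Y_{(2^j,2^{j+1}]}\le G<\infty\quad\text{almost surely}.
\]
So $y_L\to0$ in probability along powers of two, and $m_t\to0$.
\end{proof}

\section{The renormalization step}\label{sec:step}

\subsection{Gauges}
By a \emph{gauge} we mean one of the functions
\[
\rho(x)=(1+x^+/\ell)^p\quad(p=0,\dots,4)\qquad\text{or}\qquad\rho(x)=e^{-x/\ell},
\]
where $\ell$ exceeds a large constant. Given a gauge, we put
\[
\Psi(y):=y^\gamma\rho(\gamma\log y),\qquad \cN:=\mu_t(\rho)=\E\Psi(y_L).
\]
Then $\Psi(1)=1$ and $\Psi(yy')\le\Psi(y)\Psi(y')$. Moreover $\Psi(y)/\sqrt y$ is nondecreasing and $\Psi(y)/y^{\gamma_1}$ is nonincreasing. It follows that $\Psi$ is subadditive and that, by \eqref{gam},
\begin{equation}\label{gauge}
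\E\Psi(X)\le2\Psi(\E X)\quad\text{for }X\ge0,\qquad \E\Psi(e^{V_n})\le2e^{-cn}.
\end{equation}
If $\log R\le\ell$, then $\Psi(y)\asymp y^\gamma$ on $[R^{-3/2},R^{3/2}]$. All constants in this section are independent of the gauge.

\subsection{The boundary of a block}
To control short excursions between neighboring blocks we use a weighted version of $Y_I$. For $I=(n,n']$ let
\begin{gather*}
u_I(a):=\frac{1+e^{V_a-V_n}}{(a-n)^{3/4}},\qquad
v_I(b):=\frac{1+e^{V_{n'}-V_b}}{(n'-b+1)^{3/4}},\\
W_I:=e^{V_{n'}-V_n}+\sum_{a\le b\in I}u_I(a)Z(a,b)v_I(b).
\end{gather*}
If $I'$ is adjacent to $I$ on the right, then
\begin{equation}\label{cross}
w(b,a)\le Cv_I(b)u_{I'}(a)\qquad(b\in I,\ a\in I').
\end{equation}
Also $u_{I\cup I'}\le(1+W_I)u_{I'}$ on $I'$, and $v_{I\cup I'}\le(1+W_{I'})v_I$ on $I$. Hence
\begin{equation}\label{glue}
W_{I\cup I'}\le W_I+W_{I'}+CW_IW_{I'} .
\end{equation}

\begin{lemma}\label{le:W}
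We have $\sum_{n\le3L/4}\E\Psi(W_{(0,n]})\le CL\cN$. If $\cN\le1$, then $\E\Psi(W_{(0,L]})\le C\cN$.
\end{lemma}

\begin{proof}
Define $W^+_I$ like $W_I$, but omit the three exponentials displayed in $u_I$, $v_I$ and $W_I$. Since $\sum_{d\le L}d^{-3/4}\le4L^{1/4}$,
\[
L^{-2}\sum_{0\le n<n'\le L}W^+_{(n,n']}\le Cy_L .
\]
Apply the first inequality of \eqref{gauge} to this average, and then take expectations. This gives $\sum_{n\le3L/4}\E\Psi(W^+_{(0,n]})\le CL\cN$.

Expanding $u_I$ and $v_I$, we see that $W_{(0,n]}$ is at most
\[
e^{V_n}+W^+_{(0,n]}+\sum_a e^{V_a}W^+_{(a-1,n]}+\sum_bW^+_{(0,b]}e^{V_n-V_b}
+\sum_{a\le b}e^{V_a}W^+_{(a-1,b]}e^{V_n-V_b}.
\]
The factors in each term are independent. Therefore
\[
\E\Psi(W_{(0,n]})\le Ce^{-cn}+C\sum_{j<n}(j+1)e^{-cj}\,\E\Psi(W^+_{(0,n-j]}).
\]
Since $L\cN\ge c$ by \eqref{supp}, the first claim follows. It provides $n\in[L/4,3L/4]$ such that
\[
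\E\Psi(W_{(0,n]})+\E\Psi(W_{(0,L-n]})\le C\cN .
\]
The second claim then follows from \eqref{glue}.
\end{proof}

\subsection{Coarse graining}
Cut $(0,RL]$ into the blocks $I_1,\dots,I_R$, and write $W_i=W_{I_i}$. A trajectory counted in $Y_{(0,RL]}$ \emph{meets} a block if it has a contact there, or if one of its negative excursions covers the block. For $b\in I_i$, $a\in I_j$ and $i<j$,
\[
k(a-b)\le C(j-i)^{-3/2}(iL-b+1)^{-3/4}(a-(j-1)L)^{-3/4}.
\]
For a negative excursion, the factor $e^{V_a-V_b}$ splits over $I_i,\dots,I_j$, and all these blocks are met. At the two ends of the trajectory we use $u_I,v_I\ge L^{-3/4}$. So the trajectories that meet exactly the blocks $i_1<\dots<i_r$ contribute to $y_{RL}$ at most
\begin{equation}\label{chain}
R^{-3/2}C^r\prod_{j=1}^rW_{i_j}\prod_{j=1}^{r-1}(i_{j+1}-i_j)^{-3/2}.
\end{equation}
In particular $Y_{(0,RL]}\le CL^{3/2}\prod_i(1+CW_i)$. Since $\log(1+y)\le C\Psi(y)$, letting $R\to\infty$ gives
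\begin{equation}\label{Fup}
F\le C/L\qquad\text{whenever }\cN\le1 .
\end{equation}

Now let $R\ge2$ be a power of two and $\Delta:=\log R$. A prime marks quantities at scale $t+\Delta$, except that $\varphi'$ and $\Phi'$ are derivatives. We set
\[
\nu(dx):=\min(x^+/\Delta,1)\,\mu(dx).
\]

\begin{proposition}\label{pr:step}
There are $c,C$ such that, if $\Delta\le\ell$ and $\Delta\cN\le c$, then
\begin{gather}
\cN'\le C\cN,\qquad\text{and}\quad m'\le m+C\Delta m^2\ \text{ when }\rho\equiv1,\label{persist}\\
\cN'\le C\big(\nu(\rho)+\Delta\cN^2+e^{-\Delta/8}\big).\label{flush}
\end{gather}
Suppose also that $\varphi$ vanishes on $(-\infty,0]$, is $C^2$ on $[0,\infty)$, and satisfies $|\varphi^{(j)}|\le\ell^{-j}\rho$ there for $j=0,1,2$. Then
\begin{equation}\label{euler}
\mu'(\varphi)-\mu(\varphi)=\Delta\big[\nu*\nu(\varphi)-\nu(\varphi')\big]
+O\big(\cN^2+\Delta^2\cN(\cN+\ell^{-1})^2\big).
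\end{equation}
\end{proposition}

\begin{proof}
Write $d=|j-i|$, and set
\[
z_i:=R^{-3/2}y_i,\qquad z_{ij}:=R^{-3/2}d^{-3/2}y_iy_j\quad(d\ge2).
\]
We have $\Psi(R^{-3/2})\le C/R$ and $\sum_{d\le R}\Psi(d^{-3/2})\le C\Delta$. By Lemma~\ref{le:W}, the sum of $\E\Psi$ over all the terms \eqref{chain} with a given $r$ is at most $(C\cN)^r(C\Delta)^{r-1}$. Thus
\[
\cN'\le\E\Psi\Big(\sum_i z_i\Big)+C\Delta\cN^2 ,
\]
and \eqref{persist} follows by subadditivity.

To prove \eqref{flush}, split $\sum z_i$ in two. The terms with $y_i>R^{3/4}$ contribute at most $C\nu(\rho)$. For $y\le R^{3/4}$ we have $y\le CR^{1/4}\Psi(y)$, so the sum of the other terms has mean at most $CR^{-1/4}$. By \eqref{gauge} they contribute at most $CR^{-1/8}$.

We turn to \eqref{euler}. Let $\Phi(y):=y^\gamma\varphi(\gamma\log y)$, so that $\mu'(\varphi)=\E\Phi(y_{RL})$. This function vanishes on $[0,1]$, and satisfies $|\Phi|\le\Psi$ and $|\Phi'(y)|\le C\Psi(y)/y$. Hence
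\begin{equation}\label{mod}
|\Phi(y+z)-\Phi(y)|\le C\min\big(\Psi(z),\,z\Psi(y)/y\big)\qquad(y,z>0).
\end{equation}

\emph{Step 1: reduction to pairs.} A trajectory that meets exactly two non-adjacent blocks joins them by a positive excursion. Such trajectories contribute $z_{ij}(1+O(1/d))$. Therefore
\[
y_{RL}=\sum_i z_i+\sum_{i<j}z_{ij}+\mathcal R,
\]
where $|\mathcal R|$ is bounded by $CR^{-3/2}\sum_{i<j}d^{-5/2}W_iW_j$ plus the terms \eqref{chain} with $r\ge3$. As $\Psi(d^{-5/2})\le d^{-5/4}$, we get $\E\Psi(|\mathcal R|)\le C(\cN^2+\Delta^2\cN^3)$. By \eqref{mod} we may drop $\mathcal R$.

\emph{Step 2: reduction to linked pairs.} Call a pair \emph{linked} if $\min(y_i,y_j)>d^{3/2}$. For all $y>0$,
\begin{equation}\label{sums}
\sum_{d\le R}d^{-3/2}y\,\ind_{\{y\le d^{3/2}\}}+\sum_{d\le R}\ind_{\{y>d^{3/2}\}}\le C\Psi(y).
\end{equation}
We use the second bound in \eqref{mod} and the fact that $\Psi(y)/y$ is nonincreasing. Dropping all the unlinked pairs then changes $\Phi$ by at most
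\[
C\sum_i\Psi(z_i)\sum_{j\ne i}d^{-3/2}y_j\ind_{\{y_j\le d^{3/2}\}}.
\]
By \eqref{sums} this has mean $O(\cN^2)$.

\emph{Step 3: additivity.} For any finite family $z_\alpha\ge0$, with $\Psi_\alpha:=\Psi(z_\alpha)$,
\begin{equation}\label{add}
\Big|\Phi\Big(\sum_\alpha z_\alpha\Big)-\sum_\alpha\Phi(z_\alpha)\Big|
\le C\sum_{\alpha\ne\beta}\min(\Psi_\alpha,\Psi_\beta,\Psi_\alpha\Psi_\beta).
\end{equation}
Indeed, suppose that the largest term $z_\beta$ is at least $1/2$. Then $\Psi_\beta\ge1/2$, and by \eqref{mod} the left side is at most $C\sum_{\alpha\ne\beta}\Psi_\alpha$. Suppose instead that all terms are below $1/2$. The left side then vanishes unless $\sum z_\alpha>1$. In that case it is at most $\sum\Psi_\alpha$, and $\sum_{\beta\ne\alpha}\Psi_\beta\ge1/2$ for every $\alpha$. This proves \eqref{add}.

Apply \eqref{add} to the $z_i$ and the linked $z_{ij}$. Two terms with no common block are independent, and we use the product. The total has mean at most $C(\cN+\Delta\cN^2)^2$. If $z_\alpha$ shares one block $i$ with a linked pair $\{i,j\}$, we bound the minimum by $\Psi_\alpha\ind_{\{y_j>|j-i|^{3/2}\}}$, where $y_j$ is independent of $z_\alpha$. By \eqref{sums}, the total has mean at most $C(\cN+\Delta\cN^2)\cN$. Both errors are $O(\cN^2)$.

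\emph{Step 4: the main terms.} The single terms give $\sum_i\E\Phi(z_i)=\mu(\varphi(\cdot-\Delta))$. Note that $\varphi(x-\Delta)=\varphi(x-x\wedge\Delta)$ for $x>0$. By Taylor's formula, this sum equals
\[
\mu(\varphi)-\Delta\nu(\varphi')+O(\Delta^2\cN/\ell^2).
\]
The linked pairs give
\[
\sum_{d=2}^{R-1}\frac{R-d}{Rd}\iint_{x_1\wedge x_2>\log d}\varphi(x_1+x_2-\log d-\Delta)\,\mu(dx_1)\mu(dx_2).
\]
Replacing the integrand by $\varphi(x_1+x_2)$ costs $O(\Delta^2\cN^2/\ell)$. The sum over $d$ then produces the weight $\min(x_1^+,x_2^+,\Delta)+O(1)$, and the $O(1)$ costs $O(\cN^2)$. The minimum equals $(x_1^+\wedge\Delta)(x_2^+\wedge\Delta)/\Delta$ unless both $x_i$ lie in $(0,\Delta)$. There $|\varphi(x_1+x_2)|\le C\Delta/\ell$. So the linked pairs give $\Delta\,\nu*\nu(\varphi)+O(\cN^2+\Delta^2\cN^2/\ell)$, and \eqref{euler} follows.
\end{proof}

\section{The flow near the critical point}\label{sec:flow}

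\subsection{Recursions for the moments}
Set
\[
\sa:=\Delta\,\nu(\mathbb R)=\int\min(x^+,\Delta)\,\mu(dx)\le\Delta m .
\]

\begin{lemma}\label{le:mom}
Fix $B\ge1$. Suppose that $m$ is small enough, $M_1\le B$ and $\Delta\le2m^{-1/2}$. Then, with constants depending on $B$,
\begin{equation}\label{recD}
M_1'=M_1+\sa D+O(m),\qquad\text{that is,}\qquad D'=(1+2\sa)D+O(m).
\end{equation}
If also $M_1\ge1/B$, then $\sa\ge c\Delta M_3^{-1/2}$ and
\begin{align}
M_3'&=M_3\big(1+2\sa+O(\sa|D|+m)\big),\label{rec3}\\
M_4'&\le M_4\big(1+2\sa+C(\sa|D|+m)\big)+C\Delta M_3 .\label{rec4}
\end{align}
\end{lemma}

\begin{proof}
Let $\bar M_p:=\nu(x^p)$, so that $0\le M_p-\bar M_p\le\Delta^pm$ for $p\ge1$. Apply \eqref{euler} with $\varphi=x^+/\ell$, $\rho=1+x^+/\ell$ and $\ell=1/m$. Then $\cN\le Cm$, and
\[
M_1'-M_1=\sa(2\bar M_1-1)+O(m).
\]
Since $\sa\Delta m\le4m$, this proves \eqref{recD}.

Now let $M_1\ge1/B$. Splitting at $x=\Delta$ gives $M_1\le\sa+(\sa M_2/\Delta)^{1/2}$, and $\sa\le2\sqrt m\le M_1/2$. Hence $\sa\ge c\Delta/M_2$. By the log--convexity of moments,
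\[
\sa\ge c\Delta M_3^{-1/2},\qquad \Delta M_{p-1}\le C\sa M_p,\qquad M_p\ge c\,m^{1-p}\qquad(p=3,4).
\]
For $p=3,4$ apply \eqref{euler} with $\varphi=(x^+/\ell)^p/12$, $\rho=(1+x^+/\ell)^p$ and $\ell=\max(1/m,(M_p/m)^{1/p})$. Again $\cN\le Cm$, and the error in $M_p$ is $O(\ell^pm^2)=O(mM_p)$. The main term of $M_p'-M_p$ is
\[
2\sa\bar M_p+p\Delta\bar M_{p-1}(2\bar M_1-1)+6\Delta\bar M_2^{\,2}\,\ind_{\{p=4\}} .
\]
Replacing $\bar M_p$ by $M_p$, and $2\bar M_1-1$ by $D$, costs $O(mM_p)$. Together with $M_2^2\le M_1M_3$, this gives \eqref{rec3} and \eqref{rec4}.
\end{proof}

From a given scale $t_0$ we build the \emph{adapted sequence} $t_{j+1}=t_j+\Delta_j$, where $\Delta_j$ is the smallest multiple of $\log2$ that is at least $m_{t_j}^{-1/2}$. Along it we write $m_j$, $\sa_j$, $D_j$, and so on, and we put
\[
\chi_j:=\prod_{i<j}(1+2\sa_i).
\]
If $m_j$ is small, \eqref{flush} gives
\begin{equation}\label{recm}
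m_{j+1}\le C\sqrt{m_j}\,(\sa_j+m_j),\qquad\text{hence}\qquad
\sqrt{m_{j+1}}\le\tfrac34\sqrt{m_j}+C\sa_j .
\end{equation}
Suppose that $M_{1,j}\le B$ and $m_j\le\bar m$ for $i\le j<n$, with $\bar m$ small. Summing \eqref{recm} gives
\begin{equation}\label{summ}
\sum_{j=i}^{n-1}\Delta_jm_j\le2\sum_{j=i}^{n-1}\sqrt{m_j}\le C\Big(1+\log\frac{\chi_n}{\chi_i}\Big).
\end{equation}
Since $2\sa_j/\chi_{j+1}=1/\chi_j-1/\chi_{j+1}$, it also gives $\sum_{j=i}^{n-1}\sqrt{m_j}/\chi_{j+1}\le C/\chi_i$. Solving \eqref{recD} backwards, we obtain
\begin{equation}\label{back}
\Big|D_i-\frac{\chi_i}{\chi_n}D_n\Big|\le C\min\Big(\sqrt{\bar m},\ \sum_{j=i}^{n-1}m_j\Big).
\end{equation}

\begin{lemma}\label{le:half}
At $h=h_c$ we have $D_t\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Consider first any $h\in U_0$. If $M_1\le1/4$ and $m$ is small, \eqref{recD} gives $M_1'\le M_1-\sa/2+C_*m$ for a constant $C_*$. By \eqref{recm}, there is $c_*>0$ such that $M_1+2C_*m$ is nonincreasing along an adapted sequence as soon as it is below $c_*$. In that case $F=0$, by \eqref{Fup}. Being below $c_*$ at a given scale is an open condition in $h$. So at $h_c$ we have $M_1+2C_*m\ge c_*$ at every scale. By Proposition~\ref{pr:apriori}, there is then $B$ such that $1/B\le M_{1,t}\le B$ for large $t$.

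Start an adapted sequence at a large scale $t$. If $\chi_n$ were bounded, then $\sum(\sa_j+m_j)$ would be finite by \eqref{summ}, and $M_{3,j}$ would be bounded by \eqref{rec3}. But then $\sa_j\ge c\Delta_jM_{3,j}^{-1/2}$ would stay away from zero, a contradiction. So $\chi_n\to\infty$, and \eqref{back} gives $|D_t|\le C\sup_{s\ge t}\sqrt{m_s}$, which tends to zero.
\end{proof}

\subsection{The critical window}
We use one exact property of the model. The variable $\log y_L$ is convex and nonincreasing in $h$, and $x\mapsto x^+e^x$ is convex and nondecreasing. Therefore \emph{$D_t$ is convex and nonincreasing in $h$}.

\begin{proposition}\label{pr:window}
There are $\delta>0$, a scale $t_0$, an open interval $U\ni h_c$ and a constant $C$ with the following property. If $h\in U$, $t\ge t_0$ and $|D_t|\le\delta$, then for all scales $s\in[t_0,t]$
\begin{gather}
m_s\le C/s,\qquad s^2/C\le M_{3,s}\le Cs^2,\qquad M_{4,s}\le Cs^3,\label{size}\\
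|Q_t-Q_s|\le C\big(|D_tQ_t|+s^{-5/2}\big).\label{cons}
\end{gather}
Moreover $D_t=O(t^{-1/2})$ at $h=h_c$.
\end{proposition}

\begin{proof}
Let $\delta_0\le1/2$ be small, and apply Lemma~\ref{le:mom} with $B=4$. Choose $t_0$ so that, at $h_c$, we have $m_s\le\delta_0^2/2$ and $|D_s|\le\delta_0/2$ for all $s\ge t_0$. In this proof $C$ does not depend on $\delta_0$ or $t_0$, while $C_1$ may. We use the adapted sequence started at $t_0$.

\emph{Step 1: bounds in terms of the accumulated error.} Assume that $m_j\le\delta_0^2$ and $|D_j|\le\delta_0$ for $j\le n$. Let
\[
e_j:=\sa_j|D_j|+m_j,\qquad \cE_n:=\sum_{j<n}e_j .
\]
By \eqref{rec3} and \eqref{rec4},
\[
M_{3,n}=M_{3,0}\,\chi_ne^{O(\cE_n)},\qquad
M_{3,n}^{1/2}\le\frac{M_{4,n}}{M_{3,n}}\le C_1t_ne^{C\cE_n},
\]
where the middle inequality is $M_3^3\le M_1M_4^2$. In the other direction, the bound $\sa_j\ge c\Delta_jM_{3,j}^{-1/2}$ gives
\[
\sqrt{\chi_{j+1}}-\sqrt{\chi_j}\ge\tfrac12\sa_j\sqrt{\chi_j}\ge\Delta_je^{-C\cE_n}/C_1\qquad(j<n).
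\]
Summing and combining these bounds,
\begin{equation}\label{chi}
|\log(\chi_n/t_n^2)|+|\log(M_{3,n}/t_n^2)|\le C_1+C\cE_n .
\end{equation}

Next we bound $m_n$. Suppose that $t_n\ge2t_0$, and let $i$ be the last index with $t_i\le t_n/2$. Put $\Sigma:=\sum_{j=i}^{n-1}\Delta_jm_j$. By \eqref{summ}, \eqref{chi} and $\chi_{i+1}\le2\chi_i$, we have $\Sigma\le C_1+C\cE_n$. By \eqref{persist}, $m_n\le m_je^{C\Sigma}$ for $i\le j<n$. Multiplying by $\Delta_j$ and summing gives $t_nm_n\le2\Sigma e^{C\Sigma}$. Thus
\begin{equation}\label{mn}
t_nm_n\le C_1e^{C\cE_n},
\end{equation}
which is also true when $t_n<2t_0$.

\emph{Step 2: the error is bounded.} By \eqref{summ}, $\cE_n\le C\delta_0(1+\log\chi_n)$. For small $\delta_0$, \eqref{chi} then gives $\cE_n\le C_1+C\delta_0\log t_n$. We fix $\delta_0$ so small that \eqref{chi}, \eqref{mn} and $m\ge cM_3^{-1/2}$ yield
\[
t_j^{-11/10}/C_1\le m_j\le C_1t_j^{-9/10}\qquad(j\le n).
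\]
In particular $t_{j+1}\le C_1t_j$, so sums with weights $\Delta_j$ can be compared with integrals. Since $m_j\le\Delta_jm_j^{3/2}$, we get $\sum_{j=i}^{n}m_j\le C_1t_i^{-1/3}$. Inserting this in \eqref{back}, and using $\sum_{j<n}\sa_j\chi_j\le\chi_n$,
\[
\sum_{j<n}\sa_j|D_j|\le|D_n|+C_1\sum_{j<n}\Delta_jt_j^{-9/10-1/3}\le C_1 .
\]
So $\cE_n\le C_1$. This proves \eqref{size} along the sequence, together with $\chi_j\asymp t_j^2$.

It follows that $m_j\le C_1\Delta_jt_j^{-3/2}$, and then \eqref{back} gives
\[
|Q_j|\le C_1\big(|D_n|t_n^{-2}+t_j^{-5/2}\big),\qquad
e_j\le C_1\Delta_jt_j\big(|D_n|t_n^{-2}+t_j^{-5/2}\big).
\]
By \eqref{recD} and \eqref{rec3}, $Q_{j+1}-Q_j=O(e_j|Q_j|+m_j/M_{3,j})$. Summing,
\[
|Q_n-Q_i|\le C_1\big(D_n^2t_n^{-2}+t_i^{-5/2}\big).
\]
This is \eqref{cons} along the sequence.

\emph{Step 3: removal of the assumptions.} The assumption on $m_j$ propagates. If $t_n$ is large, then $m_{n+1}\le2m_n\le C_1/t_n\le\delta_0^2$. Otherwise $t_{n+1}\le C_1t_n$ is one of finitely many scales, and we choose $U$ so small that $m\le\delta_0^2$ at these scales and at $t_0$.

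A scale $s\in(t_j,t_{j+1})$ is reached from $t_j$ by one shorter step. By \eqref{persist} and Lemma~\ref{le:mom}, this step preserves the bounds \eqref{size} up to a constant. It changes $D$ by $O(t_j^{-1/2})$ and $Q$ by $O(t_j^{-5/2})$. We have therefore proved \eqref{size} and \eqref{cons} for $h\in U$, under the hypothesis
\begin{equation}\label{hyp}
\max_{t_0\le s\le t}|D_s|\le\delta_0 .
\end{equation}
These bounds imply
\begin{equation}\label{Dback}
|D_s|\le C_1\big(|D_t|+s^{-1/2}\big)\qquad(t_0\le s\le t).
\end{equation}
At $h_c$ we may let $t\to\infty$, which gives $D_s=O(s^{-1/2})$.

Choose $\delta\le\delta_0/(4C_1)$. Choose $t_*$ so that, for $s\ge t_*$, we have $C_1s^{-1/2}\le\delta_0/4$ and $|D_s|\le\delta$ at $h_c$. Shrink $U$ so that $|D_s|<\delta_0$ on $U$ for $t_0\le s\le t_*$. Suppose that $|D_t|\le\delta$ at some $h\in U$ where \eqref{hyp} fails. Then $t>t_*$, and equality holds in \eqref{hyp} at some $h'$ between $h_c$ and $h$. By monotonicity, $|D_t|\le\delta$ at $h'$. Now \eqref{Dback} gives $|D_s|\le\delta_0/2$ at $h'$ for $t_*\le s\le t$, a contradiction.
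\end{proof}

We decrease $\delta$ so that $C\delta\le1/2$ in \eqref{cons}.

\subsection{The dependence on $h$}
From now on $h=h_c-\eps$, and we write $D_t(\eps)$, $Q_t(\eps)$, and so on.

\begin{proposition}\label{pr:kappa}
There are $\kappa\in(0,\infty)$, $\tau_0\in(0,1]$ and $C$ with the following property. Let $T:=(\kappa\eps)^{-1/2}$. As $\eps\searrow0$, uniformly over the scales $t\in[T^{9/10},\tau_0T]$,
\[
|D_t|\le\delta,\qquad |T^2Q_t-1|\le Ct^2/T^2+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of parameters.} Increasing $h$ by $v>0$ multiplies the weight of each trajectory with a negative excursion by at most $e^{-4\lambda v}$. The other trajectories contribute at most $2L$ to $Y_{(0,L]}$. Since $y\mapsto y^\gamma\log^+y$ is Lipschitz,
\[
M_1(\eps-v)\le e^{-4\lambda\gamma v}M_1(\eps)+CL^{-1/2}.
\]
As $M_{1,t}(0)\to1/2$, it follows that for fixed $\eps\ne0$ and large $t$, $D_t(\eps)$ has the sign of $\eps$ and stays away from zero.

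Let $s_n:=B^nt_0$, with $B$ a large integer. For large $n$ there are $\eps_n^-<0<\eps_n^+$, both tending to zero, such that
\[
D_{s_n}(\eps_n^\pm)=\pm s_n^{-1/4}.
\]
For $\eps$ between $\eps_n^-$ and $\eps_n^+$ we have $|D_{s_n}|\le s_n^{-1/4}$. If also $|D_{s_{n+1}}|\le\delta$, then \eqref{size} and \eqref{cons} improve this to $|D_{s_{n+1}}|\le CB^2s_n^{-1/4}<\delta$. By continuity from $\eps=0$, the latter bound holds on the whole interval. Then \eqref{cons} gives
\begin{equation}\label{Qn}
Q_{s_{n+1}}(\eps_n^\pm)=Q_{s_n}(\eps_n^\pm)\big(1+O(s_n^{-1/4})\big).
\end{equation}
In particular $\pm D_{s_{n+1}}(\eps_n^\pm)\ge cB^2s_n^{-1/4}$, with $c$ independent of $B$. We fix $B$ so that this exceeds $s_{n+1}^{-1/4}$. Then $|\eps_{n+1}^\pm|<|\eps_n^\pm|$.

\emph{Step 2: the third moment is stable.} For $x\le x'$ and $v>0$,
\[
e^{x'}(x'^+)^3-e^x(x^+)^3\le3v^2\big(e^{x'}x'^+-e^xx^+\big)+e^{x'}(x'^+)^4/v .
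\]
Apply this to the values of $\gamma\log y_L$ at the parameters $0$ and $\eps$, for the same charges. If $|D_t(\eps)|\asymp t^{-1/4}$, then \eqref{size} and the choice $v=t^{13/12}$ give
\[
M_{3,t}(\eps)=M_{3,t}(0)\big(1+O(t^{-1/12})\big).
\]
Define the slope
\[
q_t(\eps):=\frac{D_t(\eps)-D_t(0)}{\eps\,M_{3,t}(0)} .
\]
Since $D_t(0)=O(t^{-1/2})$, we obtain
\begin{equation}\label{slope}
\eps\,q_t(\eps)=Q_t(\eps)\big(1+O(t^{-1/12})\big)\qquad\text{when }|D_t(\eps)|\asymp t^{-1/4}.
\end{equation}

\emph{Step 3: convexity.} The slope $q_t(\eps)$ is nondecreasing in $\eps$. Put $q_n^\pm:=q_{s_n}(\eps_n^\pm)$, so that $0<q_n^-\le q_n^+$. By \eqref{Qn} and \eqref{slope},
\begin{align*}
q_{n+1}^+&\le q_{s_{n+1}}(\eps_n^+)=q_n^+\big(1+O(s_n^{-1/12})\big),\\
q_{n+1}^-&\ge q_{s_{n+1}}(\eps_n^-)=q_n^-\big(1+O(s_n^{-1/12})\big).
\end{align*}
The errors are summable. The first line shows that $q_n^+$ has a finite limit $\kappa$, and the second shows that $\kappa>0$.

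\emph{Step 4: conclusion.} Given a small $\eps>0$, choose $n$ with $\eps\in[\eps_{n+1}^+,\eps_n^+]$, and let $s:=s_{n+1}$. Then $D_s(\eps)\asymp s^{-1/4}$. Also $q_s(\eps)$ lies between $q_{n+1}^+$ and $q_s(\eps_n^+)$, which both tend to $\kappa$. By \eqref{slope}, $Q_s(\eps)\sim\kappa\eps=T^{-2}$. Hence $s\asymp T^{8/9}$ and $s^{-5/2}=o(T^{-2})$.

If $t\ge s$ and $|D_t|\le\delta$, then \eqref{cons} gives $|Q_t|\le3T^{-2}$. Consequently $|D_t|\le Ct^2/T^2$, and \eqref{cons} gives the stated estimate for $Q_t$. By \eqref{recD}, $D$ changes by $O(1/t)$ from one scale to the next. If $C\tau_0^2\le\delta/2$, induction shows that $|D_t|\le\delta$ on all of $[s,\tau_0T]$.
\end{proof}

\section{The scaling limit and the free energy}\label{sec:limit}

\subsection{The limit equation}
Let $\eps\searrow0$ and $T=(\kappa\eps)^{-1/2}$. Let $\Delta$ be the smallest multiple of $\log2$ that is at least $\sqrt T$. For $\tau>0$ put $t=\Delta\lfloor\tau T/\Delta\rfloor$ and
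\[
f^\eps_\tau(\varphi):=T\int\varphi(x/T)\,\mu_t(dx),\qquad
g^\eps_\tau(\varphi):=T\int\varphi(x/T)\,\nu_t(dx).
\]
Then $g^\eps_\tau\le f^\eps_\tau$, the measure $g^\eps_\tau$ is carried by $(0,\infty)$, and the two measures agree on $[\Delta/T,\infty)$.

For $\zeta>0$, call a compact interval $J\subset(0,\infty)$ \emph{$\zeta$--controlled} if
\[
\limsup_{\eps\searrow0}\ \sup_{\tau\in J}f^\eps_\tau(e^{-\zeta x})<\infty .
\]
By \eqref{supp}, such an interval is also $\zeta'$--controlled for $\zeta'>\zeta$. By \eqref{supp}, \eqref{size} and Proposition~\ref{pr:kappa}, every compact $J\subset(0,\tau_0]$ is $\zeta$--controlled for all $\zeta$.

We say that measures $f_\tau$ on $(0,\infty)$ \emph{solve} \eqref{DR} if, for every compactly supported $\varphi\in C^2[0,\infty)$ with $\varphi(0)=0$,
\begin{equation}\label{weak}
f_\tau(\varphi)-f_\sigma(\varphi)=\int_\sigma^\tau\big[f_s*f_s(\varphi)-f_s(\varphi')\big]\,ds .
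\end{equation}

\begin{lemma}\label{le:compact}
Let $J$ be $\zeta$--controlled. Every sequence $\eps\searrow0$ has a subsequence along which $f^\eps_\tau\to f_\tau$ vaguely on $(0,\infty)$ for all $\tau\in J$. The limit solves \eqref{DR}, and $f_\tau(e^{-\zeta x})$ is bounded on $J$. For $\zeta'>\zeta$ and $[\sigma,\tau]\subset J$,
\[
\int_\sigma^\tau g_s^\eps(e^{-\zeta'x})\,ds\to\int_\sigma^\tau f_s(e^{-\zeta'x})\,ds .
\]
\end{lemma}

\begin{proof}
Use \eqref{euler} with $\rho=e^{-x/\ell}$ and $\ell=T/\zeta$. Here $\cN=O(1/T)$, so the error in one step is $O(T^{-2})$. There are $O(\sqrt T)$ steps. For $\varphi$ as in \eqref{weak} we get
\[
f^\eps_\tau(\varphi)-f^\eps_\sigma(\varphi)=\int_\sigma^\tau\big[g^\eps_s*g^\eps_s(\varphi)-g^\eps_s(\varphi')\big]\,ds+O(T^{-1/2}).
\]
The Arzel\`a--Ascoli argument gives the subsequence.

It remains to exclude mass accumulating at the origin. For small $u>0$ take $\varphi(x)=u(1-e^{-x/u})$, multiplied by a fixed smooth cutoff equal to one on $[0,1]$. Then $0\le\varphi\le u$ and $\varphi'\ge-Cu$ everywhere, and $\varphi'\ge1/e$ on $[0,u]$. Hence
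\[
\limsup_{\eps\searrow0}\int_Jg_s^\eps\big((0,u]\big)\,ds\le Cu .
\]
We may therefore restrict the measures to $(u,\infty)$, pass to the limit in all the integrals, and let $u\to0$.
\end{proof}

Equation \eqref{DR} has the explicit solution \cite{DR}
\begin{equation}\label{star}
f^*_\tau(dx)=\alpha(\tau)e^{-\beta(\tau)x}dx,\qquad
\beta=\sqrt3\cot\frac{\sqrt3\,\tau}2,\quad \alpha=-\dot\beta=\frac{\beta^2+3}2,
\end{equation}
for $0<\tau<\tau^*:=2\pi/\sqrt3$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{le:rigid}
Let $(f_\tau)_{0<\tau\le\tau_0}$ solve \eqref{DR}. Write $M_p(\tau)=f_\tau(x^p)$ and $D=2M_1-1$. Suppose that
\[
M_0\le C/\tau,\qquad M_1\le1,\qquad M_3\asymp\tau^2,\qquad M_4\le C\tau^3,
\]
and that $D/M_3\to1$ as $\tau\to0$. Then $f_\tau=f^*_\tau$.
\end{lemma}

\begin{lemma}\label{le:low}
There is $A_0$ such that, for every scale $t$ and every $u>0$, the inequality $\mu_t([u,2u])\ge A_0/u$ implies $F\ge e^{-t-12u}$.
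\end{lemma}

\subsection{Convergence up to the explosion}

\begin{proposition}\label{pr:conv}
For every $\tau_1\in(\tau_0,\tau^*)$, the interval $[\tau_0/2,\tau_1]$ is $\zeta$--controlled for some $\zeta$. On this interval $f^\eps_\tau\to f^*_\tau$ vaguely on $(0,\infty)$.
\end{proposition}

\begin{proof}
By a diagonal argument, limit points exist on $(0,\tau_0]$. The bounds \eqref{size} pass to the limit, and they ensure that the first and third moments converge. By Proposition~\ref{pr:kappa}, every limit point satisfies the hypotheses of Lemma~\ref{le:rigid}. So $f^\eps_\tau\to f^*_\tau$ for $\tau\le\tau_0$.

Choose $\zeta_0\ge1$ such that $\beta+\zeta_0\ge1$ on $[\tau_0/2,\tau_1]$, and let $B$ be the maximum of $\alpha$ there. Suppose that $[\tau_0/2,\tau]$ is $\zeta$--controlled, where $\tau_0\le\tau\le\tau_1$ and $\zeta_0\le\zeta<2\zeta_0$. Let $f$ be a limit point on this interval. Using translates of $\varphi\in C_c^2(0,\infty)$ as time--dependent test functions in \eqref{weak}, we get Duhamel's formula
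\[
f_s(\varphi)=f_\sigma\big(\varphi(\cdot-s+\sigma)\big)+\int_\sigma^sf_v*f_v\big(\varphi(\cdot-s+v)\big)\,dv .
\]
The same formula holds for $f^*$. In the total variation norm weighted by $e^{-\zeta x}$, it follows that
\[
\|f_s-f_s^*\|\le C\int_{\tau_0/2}^s\|f_v-f_v^*\|\,dv .
\]
So $f=f^*$ on $[\tau_0/2,\tau]$.

Now take $\zeta'\in(\zeta,2\zeta_0)$ and a small $\theta<\tau_0/2$. Note that $f^*_s(e^{-\zeta'x})\le B$. By Lemma~\ref{le:compact}, for small $\eps$ there is $s\in[\tau-\theta,\tau]$ with $g_s^\eps(e^{-\zeta'x})\le2B$. By \eqref{flush}, one step later we have $f^\eps(e^{-\zeta'x})\le CB+1$, where $C$ is the absolute constant of that estimate up to a factor two. From this scale apply \eqref{persist}, with a single step of any length up to $3\theta T$. Its hypotheses hold if $\theta$ is small in terms of $B$ and $\zeta_0$ only. Thus $[\tau_0/2,\tau+\theta]$ is $\zeta'$--controlled. As $\theta$ does not depend on $\tau$ or $\zeta'$, we reach $\tau_1$ after finitely many repetitions.
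\end{proof}

\subsection{Proof of Theorem~\ref{th:F}}
Let $\tau<\tau^*$ be close to $\tau^*$. By Proposition~\ref{pr:conv}, some gauge satisfies $\cN=O(1/T)$ at the scale $t=\tau T+o(T)$. By \eqref{Fup},
\[
\limsup_{\eps\searrow0}T^{-1}\log F\le-\tau .
\]
On the other hand, $\beta(\tau)<0$ and $\alpha(\tau)\ge2/(\tau^*-\tau)^2$. With $u:=\sqrt{A_0}\,(\tau^*-\tau)$ we get
\[
f^*_\tau\big((u,2u)\big)\ge\alpha(\tau)\,u\ge2A_0/u .
\]
So $\mu_t([uT,2uT])\ge A_0/(uT)$ for small $\eps$, and Lemma~\ref{le:low} gives
\[
\liminf_{\eps\searrow0}T^{-1}\log F\ge-\tau-12u .
\]
Letting $\tau\nearrow\tau^*$, we obtain $\log F\sim-\tau^*T$. Since $F=2\tf$, the theorem holds with $K=2\pi/\sqrt{3\kappa}$.\qed

\section{The path behavior}\label{sec:path}

We prove Theorem~\ref{th:path}. Part (1) follows from Proposition~\ref{pr:apriori}, because $G$ is nonincreasing in $h$.

Let $\bar k(j)$ be half the probability that $S$ does not return to $0$ by time $2j$, so that $\bar k(j)\sim1/(2\sqrt{\pi j})$. Decomposing at the last zero,
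\[
Z_{2n,\omega}=\sum_{a=0}^nZ(0,a)\,\bar k(n-a)\big(1+e^{V_n-V_a}\big)
=:\sum_{a\le n/2}Z(0,a)\,\bar k(n-a)+\mathcal R_n .
\]
We claim that $\sqrt n\,\mathcal R_n\to0$ in probability. As $\mathcal R_n$ is nonincreasing in $h$, we may take $h=h_c$. By \eqref{gam}, with probability tending to one,
\begin{equation}\label{event}
e^{V_j-V_b}\le n^{-2}\qquad\text{whenever }0\le b\le j\le n\text{ and }j-b\ge(\log n)^2 .
\end{equation}
On this event the terms of $\mathcal R_n$ with $a\le n/2$ add up to at most $n^{-2}G$.

For the other terms we use $\sqrt n\,\bar k(n-a)\le Cn^{3/4}(n-a+1)^{-3/4}$, and we apply \eqref{cross} to the excursion that crosses a point $j\in[n/4,n/2]$. This gives, for every such $j$,
\begin{gather*}
\sqrt n\,\mathcal R_n\le n^{-3/2}G+Cn^{3/4}H_jW_{(j,n]},\\
H_j:=\sum_{b\le j}Z(0,b)\frac{1+e^{V_j-V_b}}{(j-b+1)^{3/4}} .
\end{gather*}
On the event \eqref{event} we also have
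\[
\sum_{b\le j}Z(0,b)e^{V_j-V_b}\le C(\log n)^3Z(0,j)+n^{-2}G,
\]
because $1/k(j-b)\le C(\log n)^3$ for the short excursions. Hence $\sum_{j\le n}H_j\le Cn^{1/4}G$. So $n^{3/4}H_j\le CG$ for at least half of the points $j\in[n/4,n/2]$.

Let $L\in[n,2n)$ be a power of two. By Lemma~\ref{le:W}, the average of $\E W_{(j,n]}^\gamma$ over $j\in[n/4,n/2]$ is at most $Cm_{\log L}$, which tends to zero. Thus, for any $v>0$, with probability tending to one we have $W_{(j,n]}\le v$ for more than half of these points. Some $j$ satisfies both bounds, and the claim follows.

By dominated convergence,
\[
\sqrt n\sum_{a\le n/2}Z(0,a)\bar k(n-a)\to\frac{G}{2\sqrt\pi}\quad\text{almost surely}.
\]
The term with index $a$ is the weight of the event $\{\Lambda_{2n}=2a\}$. This proves (2). The limiting probabilities in (2) add up to one. Given $\Lambda_N=2a$, the path after time $2a$ is a simple random walk conditioned to stay positive. Such a walk converges under diffusive rescaling to the Brownian meander \cite{Bo}, which proves (3).\qed

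\section{Appendix}

\subsection{A rigidity result}\label{sec:rigid}
We prove Lemma~\ref{le:rigid}. A dot denotes the derivative in $\tau$, and differential equations hold almost everywhere. By truncation, \eqref{weak} extends to $\varphi(x)=x$ and to $\varphi(x)=e^{\eta x}-1$ with $\operatorname{Re}\eta\le0$. The first choice gives $\dot D=2M_0D$. Together with the hypotheses, this shows that $D\asymp\tau^2$ on $(0,\tau_0]$.

\emph{Step 1: linearization.} For $\operatorname{Re}\eta\le0$ set
\[
u_\eta:=f_\tau(e^{\eta x}-1),\qquad r_\eta(\tau):=\exp\Big(-\int_0^\tau u_\eta\Big),\qquad s_\eta:=e^{\eta\tau/2}r_\eta .
\]
The function $r_\eta(\tau)$ is analytic in $\operatorname{Re}\eta<0$ and continuous up to the boundary. Since $|u_\eta|\le\min(2M_0,|\eta|)$,
\begin{equation}\label{rb}
|r_\eta(\tau)|\le C(1+|\eta|)^C .
\end{equation}
Put $p_\eta:=u_\eta-\eta/2$. Equation \eqref{weak} reads $\dot p_\eta=p_\eta^2-\eta^2/4+2M_0p_\eta$. As $\dot s_\eta=-p_\eta s_\eta$, we get
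\begin{equation}\label{lin}
\ddot s_\eta=2M_0\dot s_\eta+\frac{\eta^2}4s_\eta,\qquad\text{that is,}\qquad
\frac d{d\tau}\frac{\dot s_\eta}D=\frac{\eta^2}4\,\frac{s_\eta}D .
\end{equation}
This equation is even in $\eta$.

\emph{Step 2: the odd part is entire.} Let $\eta$ be imaginary, and put $o_\eta:=s_\eta-s_{-\eta}$. Since $M_2\le(M_1M_3)^{1/2}=O(\tau)$, Taylor's formula gives, as $\tau\to0$,
\[
p_\eta=O(\tau),\qquad p_\eta-p_{-\eta}=\eta D+\eta^3M_3/3+O(\tau^3).
\]
Hence $s_\eta=1+O(\tau^2)$ and $o_\eta=O(\tau^3)$. From $\dot o_\eta=-(p_\eta-p_{-\eta})s_\eta-p_{-\eta}o_\eta$ we get $\dot o_\eta/D\to-\eta-\eta^3/3$. By \eqref{lin},
\[
o_\eta(\tau)=\int_0^\tau D(\sigma)\Big[-\eta-\frac{\eta^3}3+\frac{\eta^2}4\int_0^\sigma\frac{o_\eta}D\Big]d\sigma .
\]
Since $D\asymp\tau^2$, the double integral maps a function bounded by $\tau^j$, $j\ge3$, to one bounded by $Cj^{-2}\tau^{j+2}$. So for every complex $\eta$ this equation has a unique solution that is $O(\tau^3)$. It is given by Picard iteration and is entire in $\eta$. We keep the name $o_\eta$ for it.

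For large $|\eta|$, the iteration gives $|\eta o_\eta|+|\dot o_\eta|\le C|\eta|$ when $\tau\le1/|\eta|$. By \eqref{lin}, the functions $A_\pm:=\dot o_\eta\pm\eta o_\eta/2$ satisfy
\[
\dot A_\pm=\pm\tfrac\eta2A_\pm+M_0(A_++A_-).
\]
Gronwall's inequality from time $1/|\eta|$, with $M_0\le C/\tau$, yields
\begin{equation}\label{ob}
|o_\eta(\tau)|\le C(1+|\eta|)^Ce^{|\operatorname{Re}\eta|\tau/2}.
\end{equation}

\emph{Step 3: Liouville's theorem.} Fix $\tau$. For $\operatorname{Re}\eta\ge0$ define
\[
r_\eta:=e^{-\eta\tau}r_{-\eta}+e^{-\eta\tau/2}o_\eta .
\]
On the imaginary axis this agrees with the earlier definition, so $r_\eta$ is entire by Morera's theorem. By \eqref{rb} and \eqref{ob} it has polynomial growth, hence it is a polynomial. For real $\eta\to-\infty$ we have $-u_\eta\le\min(M_0,|\eta|)$, so that
\[
0<r_\eta\le e\cdot\exp\int_{1/|\eta|}^\tau M_0=e\,\Big(\frac{D(\tau)}{D(1/|\eta|)}\Big)^{1/2}\le C|\eta| .
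\]
The degree is therefore at most one. Differentiating at $\eta=0$ gives $r_\eta=1-\eta/b$, where $1/b:=\int_0^\tau M_1$.

It follows that $u_\eta=-\dot r_\eta/r_\eta=\eta bM_1/(b-\eta)$. Inverting the Laplace transform, we find $f_\tau(dx)=ae^{-bx}dx$ with $a=b^2M_1=-\dot b$. Then $\dot D/D=2a/b=-2\dot b/b$, so $b^2D=2a-b^2$ is constant. As $\tau\to0$ we have $M_1\to1/2$ and $D/M_3=b^2D/(6M_1)\to1$, so this constant is $3$. Thus $\dot b=-(b^2+3)/2$ and $b(0+)=\infty$, which is \eqref{star}.\qed

\subsection{A lower bound strategy}
We prove Lemma~\ref{le:low}. Here block lengths are arbitrary integers. A \emph{witness} of type $(L,J)$ is a function $\xi$ of the charges of one block, with $0\le\xi\le y_L$, such that either $\xi=0$ or $\gamma\log\xi\in J$. Its \emph{mass} is $\E\xi^\gamma$, and a block is \emph{active} if its copy of $\xi$ is positive.

Put $C_2:=e^2C_0$. Suppose that a witness of type $(L,[v,v'])$ has mass at least $C_2(v'-v+1)$. Then some interval $[z,z+1]$ with $z\le v'$ carries mass at least $C_2$. Hence $\Pb(\gamma\log y_L>z-1)\ge C_0e^{1-z}$, and Lemma~\ref{le:rare} gives
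\begin{equation}\label{term}
F\ge e^{-v'}/L .
\end{equation}

We claim the following, for suitable constants $u_0$ and $A_0$. Let $u\ge u_0$, and suppose that there is a witness of type $(L,[u,2u])$ with mass at least $A_0/u$. Then either $F\ge e^{-5u}/L$, or there is a witness of type $(L',[u/4,u/2])$ with mass at least $4A_0/u$ and $L'\le Le^{5u}$.

\emph{Merging.} By \eqref{term} we may assume that the mass is below $C_2(u+1)$. Take $R=\lceil e^{u/2}\rceil$ blocks. The expected number of active ones is at most $RC_2(u+1)e^{-u}\le1/2$, if $u_0$ is large. When exactly two blocks $i<j$ are active, set
\[
\xi':=c_1R^{-3/2}(j-i)^{-3/2}\xi_i\xi_j,
\]
and otherwise set $\xi':=0$. By \eqref{jump}, this is a witness of type $(RL,[u/2,4u])$. Its mass is at least
\[
c\sum_{d<R}\frac{R-d}{Rd}\Big(\frac{A_0}u\Big)^2\ge c\,\frac{A_0^2}u .
\]
Restrict $\xi'$ to a subinterval $[v,v+u/8]$ of $[u/2,4u]$ that carries at least $1/28$ of this mass.

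\emph{Shifting.} If the restricted mass is at least $C_2(u+1)$, then \eqref{term} gives $F\ge e^{-4u}/(RL)\ge e^{-5u}/L$. Otherwise take $R'=\lfloor e^{v-u/4}\rfloor$ of the new blocks. The expected number of active ones is at most $C_2(u+1)e^{-u/4}\le1/2$. When exactly one block $i$ is active, set $\xi'':=(R')^{-3/2}\xi_i'$, and otherwise set $\xi'':=0$. This is a witness of type $(RR'L,[u/4,u/2])$, with $RR'\le e^{5u}$, and it keeps at least half of the mass. For large $A_0$ we have $cA_0^2\ge4A_0$, which proves the claim.

Increase $A_0$ so that $A_0\ge C_2u_0(u_0+1)$. Then \eqref{term} applies directly to any witness of type $(L,[u,2u])$ with $u<u_0$ and mass at least $A_0/u$. The hypothesis of the lemma provides a first witness. We iterate the claim, dividing $u$ by four each time, until the first alternative occurs or $u<u_0$. The block length never exceeds $e^{t+20u/3}$, where $u$ is the initial value. Therefore $F\ge e^{-t-12u}$.\qed

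\end{document}
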